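\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Ancient solutions with nonnegative sectional curvature]{Ancient solutions to the Ricci flow with nonnegative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study noncompact, $\kappa$-noncollapsed ancient solutions to the Ricci flow in arbitrary dimension which have bounded nonnegative sectional curvature and positive Ricci curvature. We prove that such a solution is a steady gradient Ricci soliton, provided that each of its asymptotic shrinkers is the product of a Euclidean space and a locally irreducible compact shrinker. In dimension $4$, it follows that every noncompact, $\kappa$-noncollapsed ancient solution with bounded positive sectional curvature is a steady soliton.

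No assumption is made on the curvature operator. The proof uses neither Hamilton's Harnack inequality nor any symmetry.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Blow-up limits of the Ricci flow at a finite time singularity are ancient and $\kappa$-noncollapsed \cite{Perelman}. One would like to know when such a limit has to be a soliton. In dimension $3$, Brendle \cite{Brendle} confirmed a conjecture of Perelman by showing that the Bryant soliton is the only noncompact, $\kappa$-noncollapsed ancient solution with bounded positive sectional curvature. In higher dimensions, uniqueness fails, as Lai's flying wings show \cite{Lai}. The part of Brendle's theorem which can survive is that the solution is a steady soliton.

The known extensions of this statement replace the sectional curvature by a stronger quantity, namely the curvature operator or the complex sectional curvature. There is a good reason for this. These conditions are preserved by the flow, and they imply the Harnack inequality \cite{Hamilton-Harnack},\cite{Brendle-Harnack}, on which Perelman's theory of $\kappa$-solutions rests. Nonnegative sectional curvature is not preserved in dimension $n \geq 4$ (see \cite{Ni},\cite{Bettiol-Krishnan}), and the Harnack inequality is not available. In this paper, we work with the sectional curvature alone.

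\begin{definition}
A solution $(M,g(t))$, $t \in (-\infty,0]$, to the Ricci flow is called \emph{admissible} if it is connected, complete, and non-flat; its sectional curvature is nonnegative and bounded; and there is a constant $\kappa>0$ such that $\vol B_t(x,r) \geq \kappa r^n$ whenever $R(\cdot,t) \leq r^{-2}$ on $B_t(x,r)$.
\end{definition}

We show in Section \ref{sec.curvature} that every tangent flow at infinity of an admissible solution is a smooth shrinking gradient Ricci soliton. We refer to these solitons as the \emph{asymptotic shrinkers}. By a theorem of Munteanu and Wang \cite{Munteanu-Wang}, each of them is a finite quotient of a product $\R^k \times N$, where $N$ is compact. We call $N$ \emph{locally irreducible} if its universal cover is not a Riemannian product.

\begin{theorem}
\label{main}
Let $(M,g(t))$ be a noncompact admissible solution of dimension $n$ with positive Ricci curvature. Suppose that every asymptotic shrinker has the form $\R^k \times N$, where $N$ is compact and locally irreducible. Then $(M,g(t))$ is a steady gradient Ricci soliton.
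\end{theorem}

The compact shrinker $N$ need not be round, Einstein, or stable, and we do not assume that the asymptotic shrinker is unique. In dimension $4$, positive sectional curvature forces the asymptotic shrinkers to have the required form:

\begin{corollary}
\label{dim4}
Every four-dimensional noncompact admissible solution with positive sectional curvature is a steady gradient Ricci soliton.
\end{corollary}

The solitons which occur in Corollary \ref{dim4} have been classified by Deng \cite{Deng} (see also \cite{Fang}); they are the Bryant soliton and Lai's solitons. If the Ricci curvature is not strictly positive, we obtain:

\begin{corollary}
\label{splitting}
Let $(M,g(t))$ be a simply connected admissible solution whose asymptotic shrinkers are as in Theorem \ref{main}. Then $(M,g(t))$ is the product of a Euclidean space $\R^l$, $l \geq 0$, and either a compact ancient solution or a steady gradient Ricci soliton.
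\end{corollary}

\begin{remark}
Our results have two limitations. In dimension $n \geq 5$, we do not treat asymptotic shrinkers with several compact factors, or quotients in which the group acts nontrivially on $\R^k$. Moreover, the sign of the sectional curvature is used throughout. In particular, we do not settle Haslhofer's conjecture \cite[Conjecture 1.7]{Haslhofer} on asymptotically cylindrical flows with no curvature assumption.
\end{remark}

We briefly review earlier work. Brendle and Naff \cite{Brendle-Naff} extended \cite{Brendle} to solutions which are uniformly PIC and weakly PIC2. Hebbar \cite{Hebbar} treated solutions with nonnegative curvature operator which are asymptotic to $\R \times S^{n-1}$. Bamler and Lai \cite{Bamler-Lai} derived precise asymptotics for solutions asymptotic to a round cylinder $\R^k \times S^{n-k}$, and classified those with nonnegative curvature operator and dominant linear mode. Chan and Lai \cite{Chan-Lai} characterized the Bryant soliton among steady solitons by its asymptotics alone. Tangent flows at infinity of solutions with nonnegative Ricci curvature were studied by Deng, Wang, and Zhang \cite{Deng-Wang-Zhang}.

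The closest result to ours is due to Li, Qu, Song, and Wu \cite{LQSW}, who classified four-dimensional $\kappa$-solutions with nonnegative curvature operator. As part of their argument, they construct a solution of the heat equation whose Hessian is a multiple of the Ricci tensor. We follow them in this strategy, and in the use of a Gaussian integral estimate with a curvature weight for the Lichnerowicz equation. Lemma \ref{near.S2} below is a version of an argument of theirs. Their proof relies on the Harnack inequality and on the expansions in \cite{Bamler-Lai}, neither of which is available in our setting. The idea of dividing by the scalar curvature goes back to Anderson and Chow \cite{Anderson-Chow}. We also use Ni's observation \cite{Ni} that the heat equation preserves convexity along a Ricci flow with nonnegative sectional curvature.

The proof of Theorem \ref{main} is organized as follows. In Section \ref{sec.curvature}, we recover Perelman's local curvature estimates without the Harnack inequality. In Section \ref{sec.weighted}, we introduce a scale invariant norm for solutions of the parabolic Lichnerowicz equation, and show that it is controlled by the region where the flow is close to a shrinker. In Section \ref{sec.dominant}, we prove that every solution of this equation approaches a multiple of the Ricci tensor as time increases. This is where the irreducibility of $N$ enters.

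In Section \ref{sec.proof}, we take a Busemann function $b$ at a very negative time $s$. We evolve a convex function of $b$ by the heat equation, and a cutoff of $db$ by the Hodge heat equation. This gives a function $U$ and a one-form $V$. The main new point is that the size of $\nabla^2 U$ at the final time controls the total dissipation of $V$ in the directions tangent to $N$. This leads to a dichotomy, which takes the place of an asymptotic expansion. If $\nabla^2 U$ is large at the final time, then a multiple of $U$ converges to a soliton potential as $s \to -\infty$. If it is small, then $V$ has a nonzero limit, and this limit is a multiple of the differential of a soliton potential. The known results that we use are collected in Appendix \ref{known}.

\section{Curvature estimates without the Harnack inequality}
\label{sec.curvature}

We fix a point $x_0 \in M$, and put $\tau = -t$ and $\Box = \frac{\partial}{\partial t} - \Delta$. Let
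\[K = (4\pi\tau)^{-\frac{n}{2}} e^{-f}, \qquad d\nu_t = K \, dv_t\]
be the conjugate heat kernel based at $(x_0,0)$, where $dv_t$ is the volume form of $g(t)$. Let $p_t$ be an $H_n$-center of $\nu_t$ (see Theorem \ref{bamler.1}).

We write $\Rm(h)_{ik} = R_{ijkl} h^{jl}$, so that $\Rm(g) = \Ric$, and we denote by $D_t$ the time derivative in an evolving orthonormal frame. The parabolic Lichnerowicz equation then reads
\begin{equation}
\label{lich}
D_t h = \Delta h + 2 \Rm(h).
\end{equation}
It is satisfied by $\Ric$ and by $g + 2(t-s)\Ric$ for each $s$. If a one-form $V$ satisfies $D_t V = \Delta V$, which is the Hodge heat equation, then $\nabla_i V_j + \nabla_j V_i$ satisfies \eqref{lich} (see \cite[Section 5]{Brendle}). This applies to $V = dU$ if $\Box U = 0$.

If the sectional curvature is nonnegative, then $h \geq 0$ implies $\Rm(h) \geq 0$. Hence, bounded solutions of \eqref{lich} stay nonnegative, and Hamilton's strong maximum principle \cite[Section 8]{Hamilton-4D} applies to them.

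\begin{proposition}
\label{smooth.tangent}
Consider a complete ancient solution with bounded nonnegative sectional curvature whose pointed Nash entropy is bounded from below. Then every tangent flow at infinity is smooth.
\end{proposition}

\begin{proof}
Suppose not. By Theorem \ref{bamler.2}, a sequence of rescalings converges to the static flow on a Ricci flat cone $\R^j \times C(Y)$. Here $Y$ is a closed connected manifold of dimension at least $3$ which is not the unit sphere, and the convergence is smooth on the regular part $\mathcal{R}$. Since $\mathcal{R}$ is Ricci flat and has nonnegative sectional curvature, it is flat. Thus, $Y = S^{n-j-1}/\Gamma$ with $\Gamma \neq \{1\}$.

Fix a time. The approximating time slices subconverge to an $n$-dimensional Alexandrov space $Z$ of nonnegative curvature. The smooth convergence gives an open embedding $\iota: \mathcal{R} \to Z$ which is a local isometry. Let $z \in \mathcal{R}$. A minimizing geodesic starting at $\iota(z)$ is the image of a geodesic in $\mathcal{R}$, unless the latter runs into the singular set of the cone. This happens only for a set of initial directions of measure zero, and the exponential map of $Z$ is Lipschitz. Hence, almost every point of $Z$ has the form $\iota(z')$ with $d(\iota(z),\iota(z')) = d(z,z')$. As $z$ is arbitrary, $Z$ is isometric to $\R^j \times C(Y)$. So $Y$ is an iterated space of directions of $Z$, in contradiction to Theorem \ref{kapovitch}.
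\end{proof}

\begin{proposition}
\label{avr}
A complete non-flat ancient solution with bounded nonnegative sectional curvature has asymptotic volume ratio $0$ at each time.
\end{proposition}

\begin{proof}
Suppose that the asymptotic volume ratio is $v>0$ at some time, which we may take to be $0$. Going backwards in time, the volume form increases, and distances increase by at most $C|t|$ (see \cite[Lemma 8.3]{Perelman}). Therefore, $\vol B_t(x,r) \geq v r^n$ for all $x$, $t$, and $r$. By Theorem \ref{bamler.1}(c), the Nash entropy is bounded from below. By Proposition \ref{smooth.tangent}, any tangent flow at infinity is a smooth shrinker with nonnegative Ricci curvature and Euclidean volume growth. Such a shrinker is $\R^n$ by \cite[Corollary 1.1]{Carrillo-Ni}. Hence, the solution is flat.
\end{proof}

From now on, $(M,g(t))$ is admissible. In particular, $R>0$. Moreover, the time slices have uniformly bounded geometry, by Shi's estimates and the noncollapsing. Constants may depend on the solution.

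\begin{lemma}
\label{volume.curvature}
Suppose that $\vol B_t(x,r) \geq w r^n$. Then, for each $D$, we have $|\nabla^m \Rm| \leq C(w,D,m) \, r^{-m-2}$ on $B_t(x,Dr) \times [t-c(w,D) r^2,t]$.
\end{lemma}

\begin{proof}
For $m=0$, this is Perelman's Corollary 11.6 in \cite{Perelman} (see \cite[Corollary 45.1]{Kleiner-Lott}), applied at each point of a slightly larger ball. Its proof uses the curvature operator only through the inequalities $\Ric \geq 0$ and $|\Rm| \leq C(n) R$, and through the vanishing of the asymptotic volume ratio of non-flat ancient limits with bounded curvature. The last fact is now supplied by Proposition \ref{avr}. The case $m \geq 1$ follows from Shi's estimates.
\end{proof}

\begin{lemma}
\label{curvature.volume}
At each point, $\vol B_t(x,R(x,t)^{-\frac{1}{2}}) \geq c \, R(x,t)^{-\frac{n}{2}}$. Consequently, $|\nabla R| \leq C R^{\frac{3}{2}}$ and $|\frac{\partial}{\partial t} R| \leq C R^2$.
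\end{lemma}

\begin{proof}
Let $w = \frac{1}{2} \min \{\kappa,\omega_n\}$, where $\omega_n$ is the volume of the Euclidean unit ball. By Proposition \ref{avr}, we can find $r$ with $\vol B_t(x,r) = w r^n$. We claim that $r^2 R(x,t) \geq c$. Otherwise, we rescale so that $r=1$ and pass to a limit using Lemma \ref{volume.curvature}. The limit has $R=0$ at the base point at the final time, so its final time slice is flat by the strong maximum principle. Therefore, $R \leq 1$ on the unit ball for large index. The volume of this ball is then at least $\kappa>w$, a contradiction. The lemma now follows from volume comparison and Lemma \ref{volume.curvature}.
\end{proof}

Let $\mu$ denote the largest eigenvalue of the Ricci tensor. Note that $R - 2\mu \geq 0$, since this quantity is a sum of sectional curvatures.

\begin{lemma}
\label{near.S2}
For each $\varepsilon>0$, there is a constant $C$ such that
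\[R^{-2} \, |\nabla R|^2 \leq \varepsilon R + C \, (R-2\mu).\]
\end{lemma}

\begin{proof}
If this fails, then Lemma \ref{curvature.volume} and Lemma \ref{volume.curvature} produce a limit flow, defined near its final time slice, which has $R=1$, $R-2\mu=0$, and $\nabla R \neq 0$ at the base point. The final time slice is complete. The estimates of Lemma \ref{curvature.volume} pass to the limit, and $R>0$.

Put $E = R-2\mu$. At a given point, let $e_1,\hdots,e_n$ be an eigenbasis of $\Ric$, with eigenvalues $\mu=\mu_1,\hdots,\mu_n$. Extend $e_1$ by parallel transport in space and time. Then $R - 2\Ric(e_1,e_1)$ touches $E$ from above. Using $R_{1j1j} \leq \mu_j$ and $\mu_1 = \sum_{j \geq 2} \mu_j - E$, we obtain
\begin{align*}
\Box (R - 2\Ric(e_1,e_1)) &= 2|\Ric|^2 - 4 \sum_{j \geq 2} R_{1j1j} \, \mu_j \\
&\geq 2\mu_1^2 - 2\sum_{j \geq 2} \mu_j^2 \geq 4 \sum_{2 \leq j < l} \mu_j \mu_l - 4RE.
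\end{align*}
By the strong maximum principle, $E$ vanishes identically, and then $\Ric$ has rank $2$. Its kernel is parallel and independent of time. So the universal cover of the final time slice is $\Sigma \times \R^{n-2}$, where $\Sigma$ is a surface of positive curvature.

By Lemma \ref{curvature.volume}, the function $R^{-\frac{1}{2}}$ is uniformly Lipschitz on $\Sigma$. Moreover, for a small fixed $c$, each ball $B(y,cR(y)^{-\frac{1}{2}})$ in $\Sigma$ carries a definite amount of total curvature. By the Cohn-Vossen inequality, the number of disjoint balls of this kind is bounded. If $\Sigma$ were noncompact, we could find infinitely many. Hence, $\Sigma$ is compact. For the same reason,
\[\max R \leq C \min R \leq C \, \text{\rm area}(\Sigma)^{-1}.\]
Since $|\frac{\partial}{\partial t} R| \leq CR^2$, the limit extends backwards for a definite time, and the discussion above applies on this interval. The area of $\Sigma$ increases as we go backwards, so we can repeat this step indefinitely. Thus, $\Sigma$ is a compact ancient solution on which $R \cdot \text{\rm area}(\Sigma)$ is bounded. By \cite{DHS}, it is round. This contradicts $\nabla R \neq 0$.
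\end{proof}

\begin{proposition}
\label{blowdown}
The pointed Nash entropy of $(M,g(t))$ is bounded from below. Moreover, let $t_j \to -\infty$. After passing to a subsequence, the flows $(M,|t_j|^{-1} g(|t_j|t),p_{t_j})$ converge smoothly to a non-flat shrinking gradient Ricci soliton, and $f$ converges to its potential.
\end{proposition}

\begin{proof}
By Theorem \ref{bamler.1}(a),(b), there is a point $y$ with $d_t(p_t,y) \leq C\sqrt{\tau}$ and $R(y,t) \leq C\tau^{-1}$. Lemma \ref{curvature.volume} gives $\vol B_t(y,\sqrt{\tau}) \geq c\tau^{\frac{n}{2}}$. So the first statement follows from Theorem \ref{bamler.1}(c),(d). The second one follows from Theorem \ref{bamler.2} and Proposition \ref{smooth.tangent}.
\end{proof}

We will use two consequences of Proposition \ref{blowdown} repeatedly. First, Theorem \ref{bamler.1}(e) gives
\begin{equation}
\label{gaussian}
f \geq \frac{d_t(p_t,\cdot)^2}{9\tau} - C.
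\end{equation}
Second, let $D$ be given and $t \leq -1$. Then the region $B_t(p_t,D\sqrt{\tau}) \times [4t,t]$ has bounded geometry at scale $\sqrt{\tau}$, and $f$ is bounded on it, uniformly in $t$. If $D$ is large, this region contains $(p_{t'},t')$ for all $t' \in [4t,t]$.

\section{A weighted estimate for the parabolic Lichnerowicz equation}
\label{sec.weighted}

Solutions of \eqref{lich} on $M$ are always assumed to be bounded on compact time intervals.

\begin{lemma}
\label{subsolution}
There exist $\alpha>0$ and $\eta \in (0,\frac{1}{8})$ with the following property. Let $p = 1+2\eta$, let $h$ be a solution of \eqref{lich}, and let $\varphi = (|h|^2+\varepsilon^2)^{\frac{1}{2}}$ with $\varepsilon>0$. Then the function $u = (\tau\varphi)^p \, (1+\tau R)^{-\alpha p}$ satisfies
\[\Box u \leq (1-2\eta) R u - \frac{\eta}{p} \, |\nabla \log u|^2 \, u.\]
\end{lemma}

\begin{proof}
In an eigenbasis of $h$, we have $\langle \Rm(h),h \rangle = \sum_{i,j} R_{ijij} h_i h_j \leq \mu |h|^2$. This gives $\Box \varphi \leq 2\mu\varphi$. The function $Q = R+\tau^{-1}$ satisfies $\Box Q = 2|\Ric|^2 + \tau^{-2} \geq \frac{1}{n} Q^2$.

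Let $\alpha \leq 1$ and $\eta = \frac{\alpha}{8n}$. Put $\xi = \nabla \log \varphi$, $\zeta = \nabla \log Q$, and $e = \xi-\alpha\zeta$, so that $\nabla \log u = pe$. Then
\[\frac{\Box u}{pu} \leq 2\mu - \frac{\alpha}{n} R + |\xi|^2 - p|e|^2.\]
Since $|\xi|^2 \leq (1+\eta)|e|^2 + (1+\eta^{-1}) \alpha^2 |\zeta|^2$, it follows that
\[\frac{\Box u}{pu} \leq 2\mu - \frac{\alpha}{n} R + 9n\alpha |\zeta|^2 - \eta |e|^2.\]
By Lemma \ref{near.S2}, $|\zeta|^2 \leq \frac{1}{18n^2} R + C_0 (R-2\mu)$. We choose $\alpha$ so that $9n\alpha C_0 \leq 1$. Then the right hand side is at most $(1-4\eta) R - \eta |e|^2$. Since $p(1-4\eta) \leq 1-2\eta$, the assertion follows.
\end{proof}

We fix these constants, and define $dm_t = \tau^{-\frac{n}{2}} e^{-\eta f} \, dv_t$. By \eqref{gaussian} and volume comparison, $m_t(M) \leq C$. For a symmetric $(0,2)$-tensor $h$, we put
\[\|h\|_t^p = \int_M (\tau |h|)^p \, (1+\tau R)^{-\alpha p} \, dm_t.\]
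This norm is invariant under parabolic rescaling of the flow, if $h$ is left unchanged as a $(0,2)$-tensor. We always rescale tensors in this way. Note that the Ricci tensor obeys the same rule.

\begin{proposition}
\label{weighted}
Let $h$ be a solution of \eqref{lich} on $[s,-1]$, and let $t \in [s,-1]$. Then
\begin{equation}
\label{forward}
\|h\|_t \leq (s/t)^C \, \|h\|_s.
\end{equation}
Moreover, for each $q>0$, there are constants $A$ and $C$ such that
\begin{equation}
\label{tail}
\|h\|_t^p \leq (t/s)^q \, \|h\|_s^p + C \int_s^t (t/t')^q \int_{\{f \leq A\}} (|t'| \, |h|)^p \, dm_{t'} \, \frac{dt'}{|t'|}.
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be as in Lemma \ref{subsolution}. The conjugate heat equation gives
\begin{equation}
\label{power}
\Big ( \frac{\partial}{\partial t} + \Delta \Big ) K^\eta = \eta R K^\eta - \eta(1-\eta) \, |\nabla f|^2 K^\eta.
\end{equation}
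Therefore,
\[\frac{d}{dt} \int_M u K^\eta \, dv_t \leq -c \int_M (|\nabla f|^2 + |\nabla \log u|^2) \, u K^\eta \, dv_t.\]
On the other hand, Theorem \ref{entropy.facts}(a) implies $f \leq n + \tau |\nabla f|^2 - 2\tau \Delta f$. Integration by parts yields
\[-2 \int_M \Delta f \, u K^\eta \, dv_t \leq \int_M (|\nabla f|^2 + |\nabla \log u|^2) \, u K^\eta \, dv_t.\]
Combining these three inequalities, we obtain
\[\tau \, \frac{d}{dt} \int_M u \, dm_t \leq \int_M (C - cf) \, u \, dm_t.\]
To justify the computation, we insert the square of a spatial cutoff function $\chi$. The resulting cross terms are absorbed by the gradient terms, up to a multiple of $\int |\nabla \chi|^2 u K^\eta$. This error tends to $0$ by \eqref{gaussian}, because $u$ is bounded.

We have $C-cf \leq C$ everywhere, and $C-cf \leq -q$ on $\{f > A\}$ if $A$ is large. Integrating in time and sending $\varepsilon \to 0$ gives both statements.
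\end{proof}

\begin{corollary}
\label{norm.Ric}
We have $c \leq \|\Ric\|_t \leq C$ for all $t \leq -1$.
\end{corollary}

\begin{proof}
The curvature is bounded, so $\|\Ric\|_s \leq C|s|$. Moreover, $\tau |\Ric|$ is bounded on $\{f \leq A\}$. The upper bound follows from \eqref{tail} by choosing $q>p$ and sending $s \to -\infty$. The lower bound holds since the asymptotic shrinkers are not flat.
\end{proof}

\begin{corollary}
\label{compactness}
Let $\gamma \geq 0$, $t_j \to -\infty$, and $\Lambda_j \to \infty$. Suppose that $h_j$ is a solution of \eqref{lich} on $[\Lambda_j t_j,-1]$ with
\[\|h_j\|_t \leq C \, (t/t_j)^\gamma \qquad \text{for } t \in [\Lambda_j t_j,t_j].\]
After passing to a subsequence, the tensors $h_j(|t_j|t)$ converge in $C_{\text{\rm loc}}^\infty$ to a solution $h$ of \eqref{lich} on an asymptotic shrinker, and $\|h\|_t \leq C|t|^\gamma$ for $t \leq -1$. If $h = a \Ric$, then $\|h_j - a \Ric\|_{t_j} \to 0$.
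\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{blowdown}, \eqref{forward}, interior estimates, and Fatou's lemma. For the second one, we apply \eqref{tail} to $h_j - a\Ric$, with $s = \Lambda_j t_j$ and $q > \gamma p$, and use dominated convergence.
\end{proof}

\begin{lemma}
\label{start}
Let $s \leq -2$, and let $V$ be a one-form with $D_t V = \Delta V$ and $|V| \leq 1$ on $(s,-1]$. Then $h_{ij} = \nabla_i V_j + \nabla_j V_i$ satisfies $\|h\|_{s/2} \leq C |s|^{\frac{1}{2}}$.
\end{lemma}

\begin{proof}
We have $\Box |V|^2 = -2|\nabla V|^2$. Using \eqref{power}, we obtain
\[2\int_s^{s/2} \int_M |\nabla V|^2 K^\eta \, dv_t \, dt \leq \int_M K^\eta \, dv_s.\]
Hence, $\int_M |\nabla V|^2 \, dm_t \leq C|s|^{-1}$ for some $t \in (s,\frac{s}{2}]$. Since $p \leq 2$, the assertion follows from H\"older's inequality and \eqref{forward}.
\end{proof}

\section{The Ricci tensor as the dominant solution}
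\label{sec.dominant}

In this section and the next, we assume that every asymptotic shrinker has the form $\R^k \times N$, where $N$ is compact and locally irreducible. We normalize the shrinker so that $\Ric + \nabla^2 f = \frac{1}{2} g$ at time $-1$, and write $\Delta_f = \Delta - \nabla_{\nabla f}$. The operator $L = \Delta_f + 2\Rm$ is self-adjoint on $L^2(e^{-f})$ and has discrete spectrum. Moreover, $L \Ric = \Ric$. We say that a tensor is \emph{vertical} if it is a section of $\text{\rm Sym}^2 \, T^* N$.

\begin{lemma}
\label{spectrum}
The Ricci tensor of $N$ is positive definite. The largest eigenvalue of $L$ equals $1$, and its eigenspace is spanned by $\Ric$. Every eigentensor of $L$ with positive eigenvalue is vertical.
\end{lemma}

\begin{proof}
The operator $L$ preserves the decomposition of a tensor into its Euclidean, mixed, and vertical parts. On the first two parts, $L = \Delta_f \leq 0$. On the vertical part, $L$ is the sum of the Ornstein-Uhlenbeck operator on $\R^k$ and the corresponding operator $L_N$ on $N$. So it remains to study $L_N$.

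If $w \geq 0$ and $L_N w = w$, then the kernel of $w$ is parallel by the strong maximum principle. Since $N$ is locally irreducible, either $w>0$ or $w=0$. In particular, $\Ric>0$ on $N$.

Now suppose that $L_N h = \lambda h$, where $\lambda \geq 1$ and $h \neq 0$. After a change of sign, there is a constant $a>0$ such that $w = a\Ric - h$ is nonnegative and has a null vector $v \neq 0$ at some point. At that point,
\[0 \leq (L_N w)(v,v) = (1-\lambda) \, a \Ric(v,v).\]
Thus, $\lambda=1$. Consequently, $L_N w = w$, and so $w=0$.
\end{proof}

\begin{lemma}
\label{liouville}
Let $h$ be a solution of \eqref{lich} on an asymptotic shrinker. Suppose that $\|h\|_t \leq C|t|^\gamma$ for $t \leq -1$, where $\gamma<1$. Then $h$ is vertical. If $h \geq 0$, or if such a bound holds for every $\gamma>0$, then $h$ is a constant multiple of $\Ric$.
\end{lemma}

\begin{proof}
Write $g(t) = \tau \, \psi_t^* g(-1)$ and $h(t) = \tau \, \psi_t^* \hat{h}(\sigma)$, where $\psi_t$ is the soliton flow and $\sigma = -\log \tau$. Then $\frac{\partial}{\partial \sigma} \hat{h} = L\hat{h}$. Since $\eta < \frac{1}{8}$, interior estimates give
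\[|\hat{h}|+|\nabla \hat{h}| \leq C \, e^{(1-\gamma)\sigma} \, e^{\frac{|x|^2}{16}}\]
for $\sigma \leq 0$, where $x \in \R^k$. Therefore, $\hat{h}$ evolves by the semigroup of $L$ on $L^2(e^{-f})$. Sending $\sigma \to -\infty$, we see that $\hat{h}$ is a finite sum of terms $e^{\lambda\sigma} h_\lambda$, where $Lh_\lambda = \lambda h_\lambda$ and $\lambda \geq 1-\gamma > 0$. By Lemma \ref{spectrum}, $h$ is vertical. If $\gamma$ can be chosen arbitrarily small, only $\lambda=1$ occurs.

Finally, suppose that $h \geq 0$ and $h \neq 0$. The term with the smallest eigenvalue dominates as $\sigma \to -\infty$, so it is nonnegative. A nonzero, nonnegative, vertical tensor is not orthogonal to $\Ric$. Hence, the smallest eigenvalue is $1$.
\end{proof}

\begin{proposition}
\label{gap}
There exist $\delta \in (0,\frac{1}{4}]$ and $C$ with the following property. For each solution $h$ of \eqref{lich} on $[s,-1]$, there is a number $a$ such that
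\[\|h - a\Ric\|_t \leq C \, (t/s)^\delta \, \|h\|_s\]
for all $t \in [s,-1]$. In particular, $\|h\|_t \leq C \, \|h\|_s$.
\end{proposition}

\begin{proof}
Let $d(t) = \min_a \|h-a\Ric\|_t$, and let $a(t)$ be a minimizer. By \eqref{forward} and Corollary \ref{norm.Ric},
\begin{equation}
\label{increment}
|a(t)-a(t')| \leq C \, d(t) \qquad \text{for } t' \in [t,\tfrac{t}{2}].
\end{equation}
We claim that there are constants $\Lambda$ and $T$, independent of $h$ and $s$, such that
\[d(t) \leq \frac{1}{2} \sup_{[\Lambda t,t]} d \qquad \text{for } t \in [s/\Lambda,-T].\]
Otherwise, we can find $t_j \to -\infty$, $\Lambda_j \to \infty$, and solutions $h_j$ with $d(t_j)=1$, $a(t_j)=0$, and $d \leq 2$ on $[\Lambda_j t_j,t_j]$. By \eqref{increment}, $\|h_j\|_t \leq C(1+\log(t/t_j))$ on this interval. By Corollary \ref{compactness} and Lemma \ref{liouville}, a subsequence converges to a multiple of $\Ric$, and $d(t_j) \to 0$. This contradiction proves the claim.

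By \eqref{forward}, $d \leq C \, \|h\|_s$ on $[s,s/\Lambda]$. Iterating the claim gives $d(t) \leq C \, (t/s)^\delta \, \|h\|_s$ for $t \leq -T$, and \eqref{forward} extends this bound to $t \leq -1$. Summing \eqref{increment} over dyadic intervals, we see that $a=a(-1)$ has the required property.
\end{proof}

Let $H$ be the fundamental solution of the adjoint of \eqref{lich} which represents the trace at $(x_0,-1)$. Thus, $H(t)$ is a symmetric $(2,0)$-tensor for $t<-1$, and
\[\int_M \langle H(t),h(t) \rangle \, dv_t = \tr h(x_0,-1)\]
for each solution $h$ of \eqref{lich} on $[t,-1]$. Since \eqref{lich} preserves nonnegativity, $H \geq 0$. When we rescale the flow, we leave the tensor-valued measure $H \, dv_t$ unchanged.

\begin{proposition}
\label{dual}
Consider a sequence of rescalings which converges to an asymptotic shrinker. Then the rescalings of $H$ converge in $C_{\text{\rm loc}}^\infty$ to a tensor which, at each point, is a positive multiple of the Ricci tensor.
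\end{proposition}

\begin{proof}
Let $w$ be a smooth, compactly supported symmetric $(0,2)$-tensor on the shrinker at time $t_0<0$. We transplant $w$ to the $j$-th rescaled flow, and solve \eqref{lich} with this initial condition. Call the solution $h_j$. By Proposition \ref{gap}, there are bounded numbers $a_j$ such that $\|h_j-a_j\Ric\|_t \leq C|t|^\delta$ in rescaled time. The original time $-1$ corresponds to a rescaled time which tends to $0$. By interior estimates in the original flow,
\[\int_M \langle H,w \rangle \, dv = a_j \, R(x_0,-1) + o(1).\]
Along a subsequence, $a_j \to a$, and $h_j$ converges to a solution $h$ on the shrinker with $h(t_0)=w$ and $\|h-a\Ric\|_t \leq C|t|^\delta$. As in the proof of Lemma \ref{liouville}, the quantity $t^2 \int \langle h-a\Ric,\Ric \rangle \, d\nu_t$ is constant in $t$. It tends to $0$ as $t \to 0$. This gives
\[a = \frac{\int \langle w,\Ric \rangle \, d\nu_{t_0}}{\int |\Ric|^2 \, d\nu_{t_0}}.\]
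Hence, the rescalings of $H$ converge weakly to a tensor of the stated form. They are nonnegative, have locally bounded mass, and solve a linear parabolic system. Therefore, the convergence is smooth.
\end{proof}

The last result of this section shows that one-forms become closed under the evolution.

\begin{proposition}
\label{closed}
There exist $\delta'>0$ and $C$ with the following property. If $D_t V = \Delta V$ and $|V| \leq 1$ on $[s,-1]$, then
\[\int_t^{-1} \int_M |dV|^2 \, d\nu_{t'} \, dt' \leq C \, (t/s)^{\delta'}\]
for all $t \in [s,-1]$.
\end{proposition}

\begin{proof}
Let $\rho(t)$ be the infimum of $\|V(t)-dX\|_{L^2(\nu_t)}$ over all Lipschitz functions $X$. If we extend $X$ to later times by the heat equation, then $W = V-dX$ satisfies $D_t W = \Delta W$, $dW = dV$, and
\begin{equation}
\label{energy}
\frac{d}{dt} \int_M |W|^2 \, d\nu_t = -2 \int_M |\nabla W|^2 \, d\nu_t.
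\end{equation}
So $\rho$ is nonincreasing, and the integral in the statement is at most $C\rho(t)^2$. It therefore suffices to find $\Lambda$ and $T$ such that $\rho(t) \leq \frac{1}{2} \rho(\Lambda t)$ for $t \in [s/\Lambda,-T]$.

If this is impossible, we obtain $t_j \to -\infty$, $\Lambda_j \to \infty$, and solutions $W_j$ on $[\Lambda_j t_j,-1]$ such that $\|W_j\|_{L^2(\nu_t)} \leq 1$ for all $t$, while $W_j(t_j)$ has distance at least $\frac{1}{4}$ from the exact forms. We rescale the flow, and we rescale $W_j$ so that $|W_j|$ is unchanged. A subsequence converges to an ancient solution $W$ on an asymptotic shrinker, with bounded $L^2$-norm and finite total dissipation. In self-similar coordinates, the equation becomes $\frac{\partial}{\partial \sigma} \hat{W} = \Delta_f \hat{W}$. Since $\Delta_f \leq 0$, it follows that $W$ is parallel. Since $N$ has positive Ricci curvature, $W$ is the differential of a linear function on $\R^k$.

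By \eqref{energy}, there are times $t_j' \in [2t_j,t_j]$ at which $|t_j'| \int |\nabla W_j|^2 \, d\nu \leq C$. By Theorem \ref{entropy.facts}(b), the functions $|W_j|^2$ are uniformly integrable at these times. Hence, if $X_j$ is obtained by cutting off the linear function far out, then $\|W_j - dX_j\|_{L^2(\nu_{t_j'})} \leq \frac{1}{8}$ for $j$ large. This contradicts the monotonicity of $\rho$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{sec.proof}

We now assume in addition that $M$ is noncompact and $\Ric>0$. It is enough to find a time $t_0$ and a function $z$ with $\nabla^2 z = \Ric$ at time $t_0$. Indeed, $R+|\nabla z|^2$ is then constant, so $\nabla z$ is complete, and the soliton generates an eternal solution with bounded curvature. This solution agrees with $g(t)$ by forward and backward uniqueness \cite{Chen-Zhu},\cite{Kotschwar}.

Choose a sequence $s=s_j \to -\infty$ along which the rescaled flows converge to $\R^k \times N$. We usually suppress the index $j$. Let $b$ be the Busemann function of a ray in $(M,g(s))$ starting at $p_s$. We choose the sign so that $b$ is convex, and normalize by $b(p_s)=0$. After passing to a subsequence, $|s|^{-\frac{1}{2}} b$ converges to a convex, $1$-Lipschitz function $b_\infty$. This function is not constant, since it has slope $1$ along the limit ray. A convex function on a closed manifold is constant, so $b_\infty$ is a function on $\R^k$. We can therefore fix a function $\chi \in C_c^\infty(\R^k)$, $0 \leq \chi \leq 1$, such that
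\[e := (4\pi)^{-\frac{k}{2}} \int_{\R^k} \chi \, db_\infty \, e^{-\frac{|x|^2}{4}} \, dx \neq 0.\]
We transplant $\chi$ to $(M,g(s))$. On its support, $|b| \leq A|s|^{\frac{1}{2}}$ for a fixed constant $A$. Let $F$ be a smooth, nondecreasing, convex function such that $F''$ has compact support and $F'' \geq 1$ on $[-A,A]$.

We define a function $U$ and a one-form $V$ on $M \times [s,-1]$ by
\begin{align*}
&\Box U = 0, &&U(s) = |s| \, F(|s|^{-\frac{1}{2}} b), \\
&D_t V = \Delta V, &&V(s) = \chi \, db.
\end{align*}
By the maximum principle, $|\nabla U| \leq C|s|^{\frac{1}{2}}$ and $|V| \leq 1$. Finally, we put
\[\lambda = \Delta U(x_0,-1), \qquad Z_{lm} = g^{ij} \, \nabla_i V_l \, \nabla_j V_m.\]

\begin{proposition}
\label{key}
We have $\nabla^2 U \geq 0$ for $t>s$. Moreover,
\[2 \int_s^{-1} \int_M \langle H,Z \rangle \, dv_t \, dt \leq \lambda.\]
\end{proposition}

\begin{proof}
Fix $s$. Since $g(s)$ has bounded geometry, Riemannian convolution \cite{Greene-Wu} gives smooth, uniformly Lipschitz functions $b^\varepsilon$ with bounded Hessian such that $b^\varepsilon \to b$ and $\nabla^2 b^\varepsilon \geq -o(1) \, g$ uniformly as $\varepsilon \to 0$. Define $U^\varepsilon$, $V^\varepsilon$, and $Z^\varepsilon$ using $b^\varepsilon$ in place of $b$. By the choice of $F$,
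\begin{equation}
\label{initial}
\nabla^2 U^\varepsilon + o(1) \, g \geq V^\varepsilon \otimes V^\varepsilon \qquad \text{at time } s.
\end{equation}
It follows that the solution $\nabla^2 U^\varepsilon + o(1) \, (g+2(t-s)\Ric)$ of \eqref{lich} is nonnegative. This proves the first statement.

Since the sectional curvature is nonnegative, we have
\[(D_t - \Delta - 2\Rm)(V^\varepsilon \otimes V^\varepsilon) = -2Z^\varepsilon - 2\Rm(V^\varepsilon \otimes V^\varepsilon) \leq -2Z^\varepsilon.\]
We pair this inequality with $H \geq 0$ and integrate. Using \eqref{initial}, we obtain
\[2\int_s^{-1} \int_M \langle H,Z^\varepsilon \rangle \, dv_t \, dt \leq \int_M \langle H,V^\varepsilon \otimes V^\varepsilon \rangle \, dv_s \leq \Delta U^\varepsilon(x_0,-1) + o(1).\]
As $\varepsilon \to 0$, $U^\varepsilon$ and $V^\varepsilon$ converge locally smoothly to $U$ and $V$ for $t>s$. The second statement follows from Fatou's lemma.
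\end{proof}

Let $\delta$ be the constant in Proposition \ref{gap}, and put $\beta = \frac{\delta}{6}$. After passing to a subsequence, one of the following two propositions applies. Together, they prove Theorem \ref{main}.

\begin{proposition}
\label{case1}
If $\lambda \geq |s|^{2\beta}$ for all $j$, then $(M,g(-1))$ is a steady gradient Ricci soliton.
\end{proposition}

\begin{proof}
Let $h = \nabla^2 U \geq 0$ and $\gamma = 1-\beta$. By Lemma \ref{start} and Proposition \ref{gap}, $\|h\|_t \leq C|s|$ for all $t \in [\frac{s}{2},-1]$. Choose $t_j \in [\frac{s}{2},-\log |s|]$ so as to maximize $|t|^{-\gamma} \|h\|_t$ on this interval.

Interior estimates and Proposition \ref{gap} give $\lambda \leq C \, \|h\|_t$ for all $t \in [\frac{s}{2},-2]$. So the maximum is at least $c \, |s|^{2\beta} (\log |s|)^{-1}$. On the other hand, $|t|^{-\gamma} \|h\|_t \leq C\Lambda \, |s|^\beta$ for $t \in [\frac{s}{2},\frac{s}{\Lambda}]$. Consequently, $t_j/s \to 0$.

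Thus, Corollary \ref{compactness} applies to $h/\|h\|_{t_j}$. The limit is nonnegative, so it equals $a\Ric$ by Lemma \ref{liouville}. Therefore,
\[\Big \| \frac{h}{\|h\|_{t_j}} - a\Ric \Big \|_{t_j} \to 0,\]
and in particular $a \neq 0$. By Proposition \ref{gap}, the same convergence holds at each fixed time. Hence, the functions $z_j = U(\cdot,-1)/(a\|h\|_{t_j})$ satisfy $\nabla^2 z_j \to \Ric$ in $C_{\text{\rm loc}}^\infty$.

If $|\nabla z_j(x_0)|$ were unbounded, then $\nabla z_j/|\nabla z_j(x_0)|$ would subconverge to a nonzero parallel vector field. This is impossible, since $\Ric>0$. So $z_j - z_j(x_0)$ subconverges to a function $z$ with $\nabla^2 z = \Ric$.
\end{proof}

\begin{proposition}
\label{case2}
If $\lambda \leq |s|^{2\beta}$ for all $j$, then $(M,g(t_0))$ is a steady gradient Ricci soliton for some $t_0$.
\end{proposition}

\begin{proof}
In this proof, $h_{lm} = \nabla_l V_m + \nabla_m V_l$ and $t_* = -|s|^{\frac{1}{3}}$.

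\textit{Step 1:} We claim that
\begin{equation}
\label{step1}
\|h\|_t \leq C \, (|s|^{-\frac{1}{4}} |t|^{\frac{3}{4}} + |s|^\beta) \qquad \text{for } t \in [\tfrac{s}{2},t_*],
\end{equation}
where $C$ is independent of $j$. Suppose that the ratio of the two sides tends to infinity at times $t_j'$. Let $t_j$ maximize $|t|^{-\frac{3}{4}} \|h\|_t$ over $[\frac{s}{2},t_j']$, and put $m_j = \|h\|_{t_j}$. Then
\[|s|^{-\beta} \, m_j \to \infty, \qquad |s|^{\frac{1}{4}} \, |t_j|^{-\frac{3}{4}} \, m_j \to \infty.\]
By Lemma \ref{start} and Proposition \ref{gap}, $m_j \leq C|s|^{\frac{1}{2}}$. Hence, $t_j/s \to 0$. By Corollary \ref{compactness} and Lemma \ref{liouville}, the rescalings of $h/m_j$ at time $t_j$ subconverge to a nonzero vertical tensor $h_\infty$ on an asymptotic shrinker.

The integral in Proposition \ref{key} is invariant under rescaling, if $V$ is left unchanged as a one-form. Since $\lambda/m_j^2 \to 0$, it follows that $m_j^{-2} \langle H,Z \rangle \to 0$ in $L^1$ on the rescaled flows. We now regard $H$, $h$, and $\nabla V$ as matrices. Since $H \geq 0$, we have
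\[|HhH|^2 \leq 4 \, |H|^2 \, |(\nabla V) H|^2 \leq 4 \, |H|^3 \, \langle H,Z \rangle.\]
By Proposition \ref{dual}, this gives $\Ric \, h_\infty \Ric = 0$. But $h_\infty$ is vertical, and $\Ric$ is positive definite on $TN$. So $h_\infty=0$. This contradiction proves \eqref{step1}.

\textit{Step 2:} By \eqref{step1}, $\|h\|_{t_*} \leq C|s|^\beta$. Proposition \ref{gap} gives numbers $a_j$ such that
\begin{equation}
\label{step2}
\|h-a_j\Ric\|_t \leq C \, |s|^{\beta-\frac{\delta}{3}} \, |t|^\delta = C \, |s|^{-\beta} \, |t|^\delta \qquad \text{for } t \in [t_*,-1].
\end{equation}
Since $|V| \leq 1$, interior estimates give $|h| \leq C$ at time $-1$. So the sequence $a_j$ is bounded. Note that $|s|^\beta \leq |t|^{\frac{1}{4}}$ for $t \leq t_*$. Combining \eqref{step1} and \eqref{step2}, we conclude that
\begin{equation}
\label{allscales}
|t|^{-\frac{1}{2}} \, \|h\|_t \leq C \, (|t|^{-\frac{1}{4}} + (t/s)^{\frac{1}{4}}) \qquad \text{for } t \in [\tfrac{s}{2},-1].
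\end{equation}

\textit{Step 3:} We next show that $V$ does not degenerate. Let
\[\theta(t) = |t|^{-\frac{1}{4}} + (t/s)^{\delta''}, \qquad \delta'' = \min \{\tfrac{1}{4},\tfrac{\delta'}{2}\}.\]
The tensor $h$ satisfies \eqref{lich}, and the two-form $dV$ satisfies the Hodge heat equation. We apply interior estimates to each of them, using \eqref{allscales} and Proposition \ref{closed}. For each fixed $D$ and all $t \in [\frac{s}{8},-1]$, this gives
\[|t|^{\frac{1}{2}} \, |\nabla V| + |t| \, |\nabla^2 V| \leq C \, \theta(t) \qquad \text{on } B_t(p_t,D|t|^{\frac{1}{2}}) \times [2t,t].\]
Let $\ell(t) = |V|^2(p_t,t)$. Since $\frac{\partial}{\partial t} |V|^2 = 2\langle V,\Delta V \rangle$ and $|V| \leq 1$, it follows that
\begin{equation}
\label{chain}
|\ell(2t)-\ell(t)| \leq C \, \theta(t).
\end{equation}

We now rescale the flow at time $s$, keeping $|V|$ unchanged. Then $V$ converges to the bounded solution of the Euclidean heat equation on $\R^k \times (-1,0)$ with initial value $\chi \, db_\infty$. This solution tends to $e$ as $(x,t) \to (0,0)$. Hence, for each sufficiently large $\Lambda$, we have $\ell(s/\Lambda) \geq \frac{1}{2} |e|^2$ if $j$ is large.

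Summing \eqref{chain} over the dyadic intervals between $s/\Lambda$ and $-T$ produces an error of at most $C(\Lambda^{-\delta''} + T^{-\frac{1}{4}})$. We fix $\Lambda$ and $T$ so that this error is less than $\frac{1}{4} |e|^2$. Then, for each large $j$, there is a time $t \in [-2T,-T]$ with $\ell(t) \geq \frac{1}{4} |e|^2$. The corresponding points $p_t$ lie in a fixed compact set.

\textit{Step 4:} After passing to a subsequence, $a_j \to a$, and $V$ converges in $C_{\text{\rm loc}}^\infty$ to a one-form $V_\infty$ on $M \times (-\infty,-1)$. By Step 3, $V_\infty$ is not identically zero at some time $t_0$. By Proposition \ref{closed} and \eqref{step2},
\[dV_\infty = 0, \qquad \nabla V_\infty = \frac{a}{2} \Ric.\]
Since $\Ric>0$, the form $V_\infty$ cannot be parallel at time $t_0$. Thus, $a \neq 0$.

The function $\frac{2}{a} V_\infty(\gamma')$ is strictly increasing along each geodesic $\gamma$. So $(M,g(t_0))$ has no closed geodesics, and its soul is a point \cite{Cheeger-Gromoll}. In particular, $M$ is simply connected. Hence, $\frac{2}{a} V_\infty = dz$ at time $t_0$, and $\nabla^2 z = \Ric$.
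\end{proof}

\section{Proofs of Corollary \ref{dim4} and Corollary \ref{splitting}}

\begin{proof}[Proof of Corollary \ref{dim4}]
Let $X$ be an asymptotic shrinker. It is noncompact and non-flat. By \cite{Munteanu-Wang} and the classification of compact shrinkers in dimensions $2$ and $3$ (see \cite{Hamilton-surfaces},\cite{Ivey}), $X$ is a quotient of $\R \times S^3$ or $\R^2 \times S^2$ by a finite group $\Gamma$. This group preserves the potential, so it acts linearly on the Euclidean factor and freely on the sphere.

Since $M$ has positive sectional curvature, it is diffeomorphic to $\R^4$. Therefore, every compact subset of $X$ embeds in $\R^4$. In particular, $X$ is orientable.

An isometry of $S^3$ without fixed points preserves the orientation. So, in the first case, $\Gamma$ acts trivially on $\R$, and $X = \R \times (S^3/\Gamma)$.

In the second case, suppose that $\Gamma \neq \{1\}$. Then $\Gamma$ is generated by the product of the antipodal map of $S^2$ and a reflection of $\R^2$. So $X$ contains $([-1,1] \times S^2)/\mathbb{Z}_2$, which is a punctured $\mathbb{RP}^3$. This manifold does not embed in $\R^4$, by a theorem of Epstein \cite{Epstein}. Thus, $X = \R^2 \times S^2$.

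In both cases, Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{splitting}]
By the strong maximum principle and forward uniqueness, the solution splits as $\R^l \times M'$, where $M'$ has positive Ricci curvature at all sufficiently negative times, and hence at all times. The factor $M'$ is admissible. If $X'$ is an asymptotic shrinker of $M'$, then $\R^l \times X'$ is an asymptotic shrinker of $M$. So $X' = \R^{k-l} \times N$. If $M'$ is noncompact, it is a steady gradient Ricci soliton by Theorem \ref{main}.
\end{proof}

\appendix

\section{Known results used in the paper}
\label{known}

In the first three theorems, $(M,g(t))$ is a complete ancient solution with bounded curvature, so that $R \geq 0$. The pointed Nash entropy is defined by $\mathcal{N}_{x_0,0}(\tau) = \int_M f \, d\nu_t - \frac{n}{2}$, and similarly for other base points. Bamler's results are stated for compact manifolds; for complete flows with bounded curvature, see the appendix of \cite{Bamler-pi1}.

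\begin{theorem}[Bamler \cite{Bamler-entropy}]
\label{bamler.1}
Let $t=-\tau<0$, and let $C$ denote a dimensional constant.
\begin{itemize}
\item[(a)] There is a point $p_t$, called an $H_n$-center, with $\int_M d_t(p_t,\cdot)^2 \, d\nu_t \leq H_n \tau$. Here $H_n$ depends only on $n$.
\item[(b)] $\int_M R \, d\nu_t \leq \frac{n}{2\tau}$.
\item[(c)] $\vol B_t(y,r) \leq C \exp(\mathcal{N}_{y,t}(r^2)) \, r^n$.
\item[(d)] $\mathcal{N}_{x_0,0}(2\tau) \geq \mathcal{N}_{y,t}(\tau) - C(1+\tau^{-\frac{1}{2}} d_t(p_t,y))$.
\item[(e)] $K(y,t) \leq C \, \tau^{-\frac{n}{2}} \exp \big ( -\mathcal{N}_{x_0,0}(\tau) - \frac{d_t(p_t,y)^2}{9\tau} \big )$.
\end{itemize}
\end{theorem}

\begin{theorem}[Bamler \cite{Bamler-compactness}, {\cite[Section 2]{Bamler-structure}}]
\label{bamler.2}
Suppose that $\mathcal{N}_{x_0,0}$ is bounded from below. Then each sequence of blow-downs has a subsequence which $\mathbb{F}$-converges to a metric soliton, called a tangent flow at infinity. Its singular set has codimension at least $4$. On the regular part, the limit is a shrinking gradient Ricci soliton, and the metrics and conjugate heat kernels converge smoothly. If the limit is $\R^n$, then $(M,g(t))$ is flat.

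The tangent flows at singular points of the limit are static flows on singular Ricci flat cones, and they are again $\mathbb{F}$-limits of rescalings of $(M,g(t))$, with the same regularity properties. By dimension reduction, if there is a singular point, then some such limit is $\R^j \times C(Y)$, where $Y$ is a closed connected Einstein manifold of dimension at least $3$ other than the unit sphere.
\end{theorem}

\begin{theorem}
\label{entropy.facts}
The conjugate heat kernel has the following properties.
\begin{itemize}
\item[(a)] $\tau(2\Delta f - |\nabla f|^2 + R) + f - n \leq 0$ \textup{(Perelman \cite[Section 9]{Perelman}; see \cite{Chau-Tam-Yu} for the complete case)}.
\item[(b)] If $\int_M \phi^2 \, d\nu_t = 1$, then $\int_M \phi^2 \log \phi^2 \, d\nu_t \leq 4\tau \int_M |\nabla \phi|^2 \, d\nu_t$ \textup{(Hein and Naber \cite{Hein-Naber})}.
\end{itemize}
\end{theorem}

\begin{theorem}[Kapovitch \cite{Kapovitch}]
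\label{kapovitch}
Let $Z$ be an $n$-dimensional Gromov-Hausdorff limit of $n$-dimensional Riemannian manifolds with a uniform lower bound for the sectional curvature. Then all iterated spaces of directions of $Z$ are homeomorphic to spheres.
\end{theorem}

The proof of Theorem \ref{kapovitch} is local, and applies to pointed limits of complete manifolds.

\end{document}
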